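# Multinorm equations and the fibration method over number fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\to\mathbf P^1$ be a fibration into rationally connected varieties over a number field. Suppose that the Brauer–Manin obstruction controls the rational points of the smooth fibres. We prove that it controls those of $X$ in two cases: the non-split locus has degree at most three, or it consists of any number of rational points and at most one quadratic point. There is no condition on the ground field, on the splitting fields, or on the Brauer groups of the fibres. In particular, Colliot-Thélène's conjecture holds for every multinorm equation $\prod_jN_{L_j/k}(z_j)=P(t)$ in which $P$ has at most two distinct roots outside $k$.

## 1. Introduction

Let $k$ be a number field and let $L_j/k$ be finite extensions. Demarche and Wei [DW] study the equation $\prod_jN_{L_j/k}(z_j)=c$. By Sansuc [San], the Brauer–Manin obstruction is the only obstruction to the Hasse principle and weak approximation for it, so the task is to compute that obstruction. For
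$$\prod_jN_{L_j/k}(z_j)=P(t),\qquad 0\ne P\in k[t],\tag{1.1}$$
the analogue of Sansuc's theorem is an open case of Colliot-Thélène's conjecture. It is the basic example of the problem below.

A smooth proper variety $X$ *satisfies (BM)* if $X(k)$ is dense in $X(\mathbf A_k)^{\mathrm{Br}(X)}$. A variety is *split* if it contains a geometrically integral open subset.

**Fibration problem** [HWW, Question 1.2]. *Let $X$ be smooth, proper and irreducible over $k$. Let $\pi:X\to\mathbf P^1_k$ be dominant, with rationally connected geometric generic fibre. If all but finitely many fibres over $\mathbf P^1(k)$ satisfy (BM), does $X$?*

The *type* of $\pi$ is the list of degrees of the closed points with non-split fibre. The *rank* is their sum.

### Previous results

Over an arbitrary number field, a positive answer was known in these cases:

* Rank at most $2$. Also rank $3$, if the non-split fibres are split by quadratic extensions, with one exception allowed over a rational point. This is due to Harpaz–Wei–Wittenberg [HWW], after Harari and Colliot-Thélène–Skorobogatov.
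* Type $(1,\dots,1)$, if the splitting fields are abelian and the smooth fibres satisfy the Hasse principle and weak approximation (Kai [Kai], extending [HSW]).

Over $\mathbf Q$, it was also known in these cases:

* Type $(1,\dots,1)$ (Harpaz–Wittenberg [HW] and Matthiesen [Mat], after [BrM]).
* Type $(2,1)$ (Browning–Schindler [BS], after [BHB]).
* Type $(3)$, if the splitting field is cyclic, or almost abelian and non-abelian ([HWW], using Heath-Brown–Moroz [HBM]).
* Certain fibrations of type $(2,1,\dots,1)$ with imaginary quadratic residue field (Achenjang–Woo [AW], building on Green–Sawhney [GS]). Achenjang and Woo point out that their theorem on prime values does not give the unrestricted statement.

Irving [Ir] and Shute [Sh] treat some further types over $\mathbf Q$, for special splitting fields.

### New results

**Theorem A.** *Over every number field, the fibration problem has a positive answer for all fibrations of type $(1,\dots,1)$, $(2,1,\dots,1)$ or $(3)$. In particular it has a positive answer in rank at most three.*

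**Corollary B.** *Let $k$ and the $L_j$ be arbitrary. The smooth proper models of (1.1) satisfy (BM) if either*

1. *$P$ has at most two distinct roots outside $k$; or*
2. *$P$ has at most three distinct roots, and $\gcd_j[L_j:k]$ divides $\deg P$.*

Theorem A applies equally to conic bundles and to pencils of torsors under connected linear groups. We do not treat the types $(3,1)$, $(2,2)$ and $(4)$. In particular, (1.1) is not covered for a general cubic $P$.

Both results come from a strong approximation theorem. Let $a_i$ be finitely many algebraic numbers, pairwise non-conjugate over $k$. Put $K_i=k(a_i)$. Let $L_i/K_i$ be finite field extensions and $b_i\in K_i^*$. Let $Y\subset(\mathbf A^2\smallsetminus0)\times\prod_iR_{L_i/k}\mathbf A^1$ be defined by
$$x-a_iy=b_iN_{L_i/K_i}(u_i)\quad\text{for all }i,\tag{1.2}$$
together with the open condition that, for each $i$, at most one of the $[L_i:k]$ geometric coordinates of $u_i$ vanishes. This is the variety called $W$ in [HW] and [HWW].

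**Theorem C.** *Suppose that the degrees $[K_i:k]$ are $(1,\dots,1)$, $(2,1,\dots,1)$ or $(3)$. Then $Y$ satisfies strong approximation off any place $v_0$: if $Y(\mathbf A_k)\neq\emptyset$, then $Y(k)$ is dense in the adelic points away from $v_0$.*

By [HW, Corollary 9.10], this also proves the Harpaz–Wittenberg conjecture [HW, Conjecture 9.1] for these degrees.

*Proof of Theorem A.* Choose the coordinate so that the fibre at infinity is split, and let the $a_i$ represent the points with non-split fibre. By [HWW, Proposition 6.1, and Theorem 4.1 with its corollaries], the fibration problem for $\pi$ has a positive answer provided that, for all $L_i$ and $b_i$, the variety $Y$ satisfies strong approximation off every finite place. This is Theorem C. ∎

*Proof of Corollary B.* Property (BM) is a birational invariant of smooth proper rationally connected varieties. Take a model fibred by $t$. Its general fibres compactify torsors under a torus, so they satisfy (BM) by [San]. The fibres over finite points with $P(t)\ne0$ are split, which gives (1).

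For (2), write $\deg P=\sum n_j[L_j:k]$ with $n_j\in\mathbf Z$. The substitution $z_j\mapsto t^{n_j}z_j$ shows that the fibre at infinity is split too. ∎

### Method

We prove that suitably weighted norms are Gowers uniform in short boxes inside progressions of large modulus (§4). As in [BrM], nilsequences are pulled back along the norm map. The large modulus lets us prove a variance estimate for *varying* linear forms, against a sieve weight on an arbitrary irreducible polynomial (§5).

We then write one norm as a product of two, as in [BHB]. The variance estimate settles both the quadratic case (§6) and the cubic case (§7). The use of Gowers norms for such bilinear sums is inspired by [GS], and the cross product in §7 by [HB].

## 2. Reduction to an integral problem

We write $\operatorname{Nm}$ for the norm to $\mathbf Q$. A subscript $p$ means $\otimes\mathbf Z_p$, a hat means $\otimes\widehat{\mathbf Z}$, and $L_{\mathbf R}=L\otimes\mathbf R$.

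Adding an index with $L_i=K_i$ and $b_i=1$ does not change $Y$. So there are two cases to treat:

* **(Q)** The indices are $0,\dots,r$ with $r\ge1$, the field $K=K_0$ is quadratic, and $K_i=k$ for $i\ge1$.
* **(C)** The only index is $0$, and $K=K_0$ is cubic.

Rescaling $y$, we assume that the $a_i$ are algebraic integers. Put $m_i=[L_i:K_i]$ and $m_*=\prod m_i$. The group $\mathbf G_m$ acts on $Y$ by
$$\lambda\cdot(x,y,u_i)=(\lambda^{m_*}x,\lambda^{m_*}y,\lambda^{m_*/m_i}u_i).$$

Fix an adelic point and a neighbourhood of it. Let $S$ be a finite set of rational primes, containing the prime below $v_0$ if $v_0$ is finite. Take $S$ so large that outside $S$:

* the neighbourhood only requires integrality;
* the $L_i$ are unramified over $\mathbf Q$;
* the $b_i$, and all differences of distinct $k$-conjugates of the $a_i$, are units.

Then $O_K=O_k[a_0]$ outside $S$.

Since $Y$ is smooth over $\mathbf A^2\smallsetminus0$, we may assume that the $u_i$-coordinates of our local points above $S\cup\{\infty\}$ are invertible. Acting by an integer supported on $S$, we may assume that all coordinates are integral above $S$. Outside $S$, choose the local points with $(x,y)=(1,0)$ and $u_i$ a unit of norm $b_i^{-1}$. We obtain a solution of (1.2) with coordinates $\hat u_i\in\widehat O_{L_i}$, and an archimedean solution with coordinates $u_{i,\infty}$.

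**Proposition 2.1.** *Prescribe neighbourhoods of the $\hat u_i$ above $S$ and of the $u_{i,\infty}$. For every sufficiently large real $B$, the system (1.2) has a solution with $u_i\in O_{L_i}$ such that $u_i$ and $B^{-1/m_i}u_i$ lie in these respective neighbourhoods, and each $\operatorname{Nm}u_i$ is squarefree outside $S$.*

*Deduction of Theorem C.* Such a solution is an integral point of $Y$ at every finite $v$ outside $S$. Indeed, $x$ and $y$ are integral at $v$. Squarefreeness prevents two geometric coordinates of $u_i$ from vanishing modulo $v$. It also prevents $v$ from dividing both $x$ and $y$, since $[K:k]\ge2$.

The quotient of the idele group by the closure of $k^*k_{v_0}^*\prod_{v\nmid S\infty}O_v^*$ is compact. By recurrence in this group, there are arbitrarily large reals $\tau$ and elements $\lambda\in k^*$ such that:

* $\lambda$ is a unit outside $S$;
* $\lambda$ is close to $1$ at the places $v\neq v_0$ above $S$;
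* $\lambda/\tau$ is close to $1$ at the archimedean places $v\ne v_0$.

Apply the proposition with $B=\tau^{m_*}$ and act by $\lambda^{-1}$. ∎

## 3. Sieve weights

From now on $B\to\infty$, and *fixed* means independent of $B$. Other objects may depend on $B$. Our asymptotic statements hold for every such choice, and hence uniformly. Put
$$w=\lfloor\log\log\log B\rfloor,\qquad W=w!,\qquad T=B^{1/\sqrt{\log\log B}},\qquad R=B^\eta .$$
Here $\eta>0$ is fixed and small in terms of the number and degrees of our fields. Every fixed nonzero integer eventually divides $W$. A prime is *large* if it exceeds $w$.

We also use a fixed $\delta\in(0,\eta)$. Implied constants do not depend on $\delta$ unless indicated, although $o(1)$ terms may. In a lattice with a fixed basis, $[H]$ denotes the vectors with coordinates in $\{0,\dots,H-1\}$.

Fix a smooth real function $\chi$ supported in $[-1,1]$ with $\int_0^\infty\chi'^2=1$. Put $c_W=\prod_{p\le w}(1-1/p)$. For $0\ne n\in\mathbf Z[1/W]$ define
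$$\nu(n)=c_W\log R\,\Bigl(\sum_{l\mid n,\ (l,W)=1}\mu(l)\,\chi\Bigl(\frac{\log l}{\log R}\Bigr)\Bigr)^2,$$
and put $\nu(0)=0$ and $\bar\nu=(1+\nu)/2$. The divisor bound gives
$$\nu(n)\le T^{o(1)}\quad\text{if $n$ has height }B^{O(1)}.\tag{3.1}$$

The next lemma is the Goldston–Yıldırım computation, in the style of [GT1, Appendix D] and [TZ].

**Lemma 3.1.** *Fix $n,t$ and $c>0$, and let $\eta$ be small in terms of $t,c$. Let $F_1,\dots,F_t$ be nonzero polynomials of bounded degree in $n$ variables over $\mathbf Z[1/W]$. Let $\rho_j(p)$ be the number of degree one primes above $p$ in a fixed number field $k_j$. Let $\mathcal E$ be a finite set of large primes and put $\sigma=\sum_{p\in\mathcal E}1/p$.*

*Suppose that on $\mathbf F_p^n$ we have $\Pr(F_j=0)\ll1/p$ for all large $p$, and that for large $p\notin\mathcal E$,*
$$\Pr(F_j=0)=\rho_j(p)/p+O(p^{-3/2}),\qquad \Pr(F_i=F_j=0)\ll p^{-2}\quad(i\neq j).$$
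*Then, averaging over the integer points of a convex body of inradius at least $B^c$,*
$$\mathbb E_x\prod_j\nu(F_j(x))=1+O(e^{O(\sigma)}-1)+o(1).\tag{3.2}$$
*If $\sigma=O(1)$, then also*
$$\sum_{w<p\le B^\delta}\mathbb E_x\,\nu(F_1(x))1_{p\mid F_1(x)}\ll\delta+o(1).\tag{3.3}$$

*Proof.* Expand the squares. There are at most $R^{2t}$ terms, each periodic with period at most $R^{2t}$. At total cost $O(B^{-c/2})$ we may therefore ignore the zeros of the $F_j$ and treat $x$ as equidistributed in residue classes.

Write $e^y\chi(y)=\int\hat\chi(\tau)e^{-i\tau y}d\tau$, with $\hat\chi$ rapidly decreasing. Put $z_j=(1+i\tau_j)/\log R$ and $z_j'=(1+i\tau'_j)/\log R$. The average becomes
$$(c_W\log R)^t\int\prod_{p>w}\mathbb E_{x\in\mathbf F_p^n}\prod_j\Bigl(1-(p^{-z_j}+p^{-z_j'}-p^{-z_j-z_j'})1_{F_j(x)=0}\Bigr)\prod_j\hat\chi(\tau_j)\hat\chi(\tau_j')\,d\tau\,d\tau'.$$
The Euler product is at most $(\log R)^{O(1)}$, so we may restrict to $|\tau_j|,|\tau_j'|\le\sqrt{\log R}$.

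Let $\zeta_j$ be the zeta function of $k_j$ without its factors above $p\le w$. By hypothesis the Euler product is
$$e^{O(\sigma+w^{-1/2})}\prod_j\frac{\zeta_j(1+z_j+z_j')}{\zeta_j(1+z_j)\zeta_j(1+z_j')}.$$
In our range, Mertens' theorem for $k_j$ gives $\zeta_j(1+z)=(1+o(1))c_W/z$. Now (3.2) follows from
$$\iint\frac{(1+i\tau)(1+i\tau')}{2+i\tau+i\tau'}\hat\chi(\tau)\hat\chi(\tau')\,d\tau\,d\tau'=\int_0^\infty\chi'^2=1.$$

For (3.3), take $t=1$. The condition $p\mid F_1(x)$ changes the factor at $p$ to
$$\Pr(F_1=0)(1-p^{-z_1})(1-p^{-z'_1})\ll\frac1p\Bigl(\frac{\log p}{\log R}\Bigr)^2(1+|\tau_1|)(1+|\tau_1'|).$$
Bound the integral absolutely and sum over $p$. ∎

By Lang–Weil, a fixed polynomial that is irreducible over $\mathbf Q$ satisfies the hypothesis on $\Pr(F_j=0)$. This applies to the norm form of a number field.

**Lemma 3.2.** *Let $L$ be a fixed number field of degree $n$, and let $y\ge w$. In a residue class of $O_L$ modulo $W$, the number of $u$ with $0<|u|\ll Z$ and $p^2\mid\operatorname{Nm}u$ for some $p>y$ is $O((Z/W)^n/y+Z^{n/2})$.*

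*Proof.* We have $p\ll Z^{n/2}$, and $u$ lies in one of $O(1)$ ideals that divide $p$ and have norm at least $p^2$. Points of the residue class lying in such an ideal are $\gg Wp^{2/n}$ apart. So there are $O(1+(Z/W)^np^{-2})$ of them. Sum over $p$. ∎

## 4. Norms are uniform in progressions of large modulus

### Tools

For a function $\Phi$ on $[H]\subset\mathbf Z^n$, extended by zero, the Gowers norm is given by
$$\|\Phi\|_{U^s}^{2^s}=H^{-n(s+1)}\sum_{x,h_1,\dots,h_s}\prod_{\omega\in\{0,1\}^s}\Phi(x+\omega\cdot h),$$
with the usual conjugations if $\Phi$ is complex.

A *nilsequence* will always have bounded complexity. It is a function $\phi(h)=\Psi(\gamma(h)\Gamma)$, where $G/\Gamma$ comes from a fixed finite list of filtered nilmanifolds, $\gamma:\mathbf Z^n\to G$ is any polynomial sequence, and $\Psi$ has bounded Lipschitz norm. Nilsequences of degree at most $s$ are closed under products.

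Call a real polynomial of bounded degree *slow* on a cube if it is the sum of an integer-valued polynomial and a polynomial that is $O(1)$ on the convex hull of the cube. Call $\gamma$ *irrational* on the cube if there is no nonzero continuous homomorphism $\varpi:G\to\mathbf R$ with $\varpi(\Gamma)\subset\mathbf Z$ such that $\varpi\circ\gamma$ is slow along a subsequence of $B$'s.

We use four known results, with $H\to\infty$.

**(N1) Equidistribution** [GT2, Theorem 8.6 and erratum]. If $\gamma$ is irrational on $[H]$, then $\mathbb E_{[H]}\phi=\int\Psi+o(1)$.

**(N2) Factorisation** [GT2, Proposition 9.2, Theorem 10.2; GTZ, Appendix D]. Fix $\varepsilon>0$. Along a subsequence, all but a proportion $\varepsilon$ of $[H]$ can be partitioned into cubes $h_0+q_0[H_1]$, with $q_0=O(1)$ and $H_1\gg_\varepsilon H$, with the following property. On each of them, $\phi$ is within $\varepsilon$ of a nilsequence of no larger degree whose polynomial sequence is irrational there. (Factor $\gamma$ into smooth, totally equidistributed and periodic sequences, and freeze the outer two.)

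**(N3) Converse theorem** [GT1, Corollary 11.6; GTZ, Appendix C]. For $n=1$, if $\mathbb E|\Phi|=O(1)$ and $\|\Phi\|_{U^{s+1}}=o(1)$, then $\mathbb E\,\Phi\phi=o(1)$ for nilsequences of degree at most $s$.

**(N4) Relative inverse theorem** [GTZ; DK, Theorem 5.1]. Given $s\ge2$ and $\varepsilon>0$, there are $c>0$ and a class $\mathcal F$ of nilsequences of degree less than $s$, with values in $[-1,1]$, with the following property. If $|\Phi|\le\Phi_0$, $\|\Phi_0-1\|_{U^{2s}}\le c$ and $\|\Phi\|_{U^s}\ge\varepsilon$, then $|\mathbb E\,\Phi\phi|\ge c$ for some $\phi\in\mathcal F$.

The references state (N4) for $n=1$. For general $n$, use the Freiman embedding $h\mapsto\sum h_j(5H)^{j-1}$, extending $\Phi$ by $0$ and $\Phi_0$ by $1$.

### The weighted norm function

A *datum* consists of the following fixed objects:

* number fields $E\subset L$ unramified outside $S$, and an $S$-unit $b\in E^*$; we put $m=[L:E]$, $d=[E:\mathbf Q]$ and $\mathcal P=bN_{L/E}$;
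* an element $\hat u\in\widehat O_L$, invertible in $L_p$ for $p\in S$ and a unit elsewhere, with $\xi:=\mathcal P(\hat u)\in\widehat O_E$;
* an element $u_\infty\in L_{\mathbf R}^*$, with image $\xi_\infty:=\mathcal P(u_\infty)$;
* neighbourhoods of $\hat u$ above $S$ and of $u_\infty$ in $L_{\mathbf R}^*$.

Choose a lattice $\Lambda\subset L$ with $\Lambda_p=O_{L,p}$ for $p\notin S$, and $d\mathcal P_{\hat u}(\Lambda_p)=O_{E,p}$ for $p\in S$. Let $M$ be a sufficiently high fixed power of $\prod_{p\in S}p$. Then $\mathcal U=L\cap(\hat u+M\widehat\Lambda)$ lies in $O_L$ and in the prescribed neighbourhood. By Hensel's lemma,
$$\mathcal P(u+p^j\Lambda_p)=\mathcal P(u)+p^jO_{E,p},\tag{4.1}$$
and uniform measure maps to uniform measure, in each of two cases:

* $p\in S$, $u\in\hat u+M\Lambda_p$ and $j\ge v_p(M)$;
* $p\notin S$, $u$ is a unit and $j\ge1$.

Normalise volumes so that $\Lambda$ and $O_E$ have covolume one. Since $\mathcal P$ is a submersion, there is a smooth $\psi\ge0$, compactly supported in the neighbourhood of $u_\infty$, such that $\mathcal P_*(\psi\,du)$ has density $1$ near a compact neighbourhood $\Omega$ of $\xi_\infty$. Put
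$$\kappa=M^{(m-1)d}\prod_{p\notin S}\operatorname{vol}(O_{E,p}^*)/\operatorname{vol}(O_{L,p}^*).$$
Taken in increasing order, the product converges to a positive number by Mertens' theorem.

Choose a *scale* $A\in[B^{1/2},B^2]$ and put $Z=A^{1/m}$. On $\mathcal X=O_E\cap(\xi+W\widehat O_E)$ define
$$\tilde f(x)=\kappa\,\nu(\operatorname{Nm}x)\sum_{u\in\mathcal U,\ \mathcal P(u)=x}\psi(u/Z).$$
Put $f(x)=0$ if $\operatorname{Nm}x$ is divisible by a large prime $p\le B^\delta$ or by the square of a large prime. Otherwise put $f(x)=\tilde f(x)$.

If $f(x)>0$, then $x=\mathcal P(u)$ with $u$ and $u/Z$ in the prescribed neighbourhoods. Outside $S$, the integer $\operatorname{Nm}u$ is then a product of distinct primes exceeding $B^\delta$. Given such an $x$, there are $O_\delta(1)$ possible ideals $(u)$. Each has $O(1)$ generators in $Z\operatorname{supp}\psi$. Hence
$$f(x)\ll_\delta\nu(\operatorname{Nm}x).\tag{4.2}$$

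A *cell* is a set $\mathcal C=x_0+Q[H]\subset\mathcal X$ within distance $o(A)$ of $A\Omega$, where
$$W\mid Q,\qquad Q=B^{o(1)},\qquad\sum_{p\mid Q,\ p>w}\frac1p=o(1),\qquad H=AB^{-o(1)},\qquad QH=o(A).$$
It is *regular* if no large prime divides both $Q$ and $\operatorname{Nm}x_0$. We identify $\mathcal C$ with $[H]$.

**Proposition 4.1.** *Fix $s\ge2$, and let $\eta$ be small in terms of $s$ and $m$. On every cell there is a function $g$ with values in $[0,1]$ and $\|f-g\|_{U^s}=o(1)$. On a regular cell, $f$ and $g$ have mean $1+O(\delta)+o(1)$.*

*Proof.* On an irregular cell $f=0$, so we take $g=0$. Let $\mathcal C$ be regular.

**Step 1: tiling the preimage.** The $u\in\mathcal U$ with $\mathcal P(u)\equiv x_0\bmod Q$ form a union of cosets of $Q\Lambda$. They are units at all $p\mid Q$ outside $S$. By (4.1) and the surjectivity of unramified norms on units, their density is
$$Q^{-d}M^{-(m-1)d}\prod_{p\mid Q,\ p\notin S}\frac{\operatorname{vol}(O_{L,p}^*)}{\operatorname{vol}(O_{E,p}^*)}=\frac{1+o(1)}{\kappa Q^d}.$$

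Fix $\varepsilon>0$ and tile these cosets by cubes $\mathcal D=u_0+Q[H']$, with $H'=\lfloor\varepsilon HZ/A\rfloor$. Consider only cubes that meet $Z\operatorname{supp}\psi$ and $\mathcal P^{-1}(\mathcal C)$. On each, $\psi(u/Z)=\psi_{\mathcal D}+o(1)$ for a constant $\psi_{\mathcal D}$, and $\mathcal P$ varies by $O(\varepsilon QH)$.

Call $\mathcal D$ *inner* if $\mathcal P(\mathcal D)\subset\mathcal C$. The other cubes map to within $O(\varepsilon QH)$ of the boundary of the parallelepiped spanned by $\mathcal C$. Comparing volumes, all the cubes together have $O(|\mathcal C|)$ points, the non-inner ones have $O(\varepsilon|\mathcal C|)$ points, and
$$\kappa\sum_{\mathcal D\text{ inner}}\psi_{\mathcal D}|\mathcal D|=(1+O(\varepsilon)+o(1))|\mathcal C|.\tag{4.3}$$

**Step 2: the mean.** We have $\nu(\operatorname{Nm}\mathcal P(u))=\nu(\operatorname{Nm}u)$. Apply Lemma 3.1 on each $\mathcal D$, with $\mathcal E$ the set of large primes dividing $Q$. Modulo these primes, $\operatorname{Nm}u$ is a nonzero constant. Letting $\varepsilon\to0$, we get $\mathbb E_{\mathcal C}\tilde f=1+o(1)$.

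By (3.3), the large primes $p\le B^\delta$ remove $O(\delta)+o(1)$ from this mean. By (3.1) and Lemma 3.2, squares of primes $p>B^\delta$ remove $o(1)$, since $|\mathcal C|=A^dB^{-o(1)}$. So $\mathbb E_{\mathcal C}f=1+O(\delta)+o(1)$.

**Step 3: nilsequences.** We claim that every nilsequence $\phi$ of degree at most $s$ on $\mathcal C$ satisfies
$$\mathbb E_{\mathcal C}\tilde f\phi=\mathbb E_{\mathcal C}\phi+o(1).\tag{4.4}$$
The pieces in (N2) are again regular cells. So by Step 2 we may assume that $\phi=\Psi(\gamma(\cdot)\Gamma)$ with $\gamma$ irrational on $\mathcal C$. By (N1) and (4.3), it suffices to show for each inner cube that
$$\mathbb E_{u\in\mathcal D}\,\nu(\operatorname{Nm}u)\phi(\mathcal P(u))=\int\Psi+o(1).$$

The function $\phi\circ\mathcal P$ is a nilsequence on $\mathcal D$ of degree at most $ms$. Restrict $\nu\circ\operatorname{Nm}-1$ to the lines in the first coordinate direction. Average the $2^{ms+1}$-th power of its $U^{ms+1}$ norm over these lines, and expand. Any two vertices of a Gowers cube are independent and uniform modulo a large prime $p\nmid Q$. So Lemma 3.1 applies, and the average is $o(1)$. By (N3), we may replace $\nu(\operatorname{Nm}u)$ by $1$.

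By (N1), it remains to prove that $\gamma\circ\mathcal P$ is irrational on $\mathcal D$. Regard $q=\varpi\circ\gamma$ as a polynomial on $E_{\mathbf R}$. Suppose that
$$q\circ\mathcal P=q_1'+q_2',$$
where $q_1'$ is integer-valued on $u_0+Q\Lambda$ and $q_2'=O(1)$ on the hull of $\mathcal D$. We show that $q$ is slow on $\mathcal C$.

Use fixed rational coordinates on $L$ and $E$. The coefficients of $q_1'$ have denominators dividing $Q^{O(1)}$. The hull of $\mathcal D$ has side $ZB^{-o(1)}$ and lies within $O(Z)$ of the origin. Hence the nonconstant coefficients of $q_2'$ are at most $B^{o(1)}/Z$.

Since $\mathcal P$ is dominant and homogeneous, composition with $\mathcal P$ is an injective linear map on polynomials of degree at most $s$, and it multiplies homogeneous degrees by $m$. Fix a left inverse $\Pi$ that is defined over $\mathbf Q$ and respects the gradings. Put $q_j=\Pi q_j'$. Then $q=q_1+q_2$, and
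$$q_1\circ\mathcal P-q_1'=q_2'-q_2\circ\mathcal P.$$
The left side has denominators $B^{o(1)}$. The right side has constant term zero, and its other coefficients are at most $B^{o(1)}/Z$. So both sides vanish.

The image under $\mathcal P$ of the hull of $\mathcal D$ contains a ball of radius $\gg_\varepsilon QH$ within $O(QH)$ of $\mathcal C$. The polynomial $q_2$ is bounded on this ball, and hence on the hull of $\mathcal C$.

The polynomial $q_1$ is integer-valued on $\mathcal P(u_0+Q\Lambda)$. For $p\mid Q$, continuity and (4.1) show that its values on $x_0+QO_E$ are $p$-integral. For $p\nmid Q$, its coefficients are $p$-integral. Thus $q_1$ is integer-valued on $x_0+QO_E$, and $q$ is slow. This proves (4.4).

**Step 4: the dense model.** We use the minimax argument of Gowers [Go] and Reingold–Trevisan–Tulsiani–Vadhan. Take a class $\mathcal F$ from (N4), and let $\mathcal K$ be the closed convex hull of $\pm\mathcal F$. Approximate $y\mapsto y_+=\max(y,0)$ by polynomials on $[-1,1]$. By (4.4), uniformly for $\phi\in\mathcal K$,
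$$\mathbb E f\phi\le\mathbb E\tilde f\phi_+\le\mathbb E\phi_++o(1).$$
Therefore
$$\min_{0\le g\le1}\max_{\phi\in\mathcal K}\mathbb E(f-g)\phi=\max_{\phi\in\mathcal K}(\mathbb Ef\phi-\mathbb E\phi_+)=o(1).$$
For a minimising $g$, (4.2) gives $|f-g|\ll_\delta\bar\nu\circ\operatorname{Nm}$. Lemma 3.1 gives $\|\bar\nu\circ\operatorname{Nm}-1\|_{U^{2s}}=o(1)$ on $\mathcal C$. Apply (N4), letting its parameter $\varepsilon$ tend to zero slowly. We obtain $\|f-g\|_{U^s}=o(1)$, and hence also $\mathbb Eg=\mathbb Ef+o(1)$. ∎

## 5. A variance estimate

Take $r\geq1$ data over the same field $E$, all at scale $B$, with associated $f_i,\mathcal X_i,\Omega_i$. Fix:

* a polynomial $F$ on the $\mathbf Q$-vector space $E^2$, irreducible over $\mathbf Q$;
* $E$-linear forms $\lambda_1^\theta,\dots,\lambda_r^\theta$ on $E^2$, depending polynomially on $\theta\in\mathbf Q^n$, such that for generic $(\theta,\theta')$ the $2r$ forms $\lambda_i^\theta,\lambda_i^{\theta'}$ are pairwise linearly independent.

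In a fixed lattice of $E^2$, take a coset of $WO_E^2$. Let $\mathcal V$ be its intersection with a cube of side at least $BT^{-O(1)}$, lying within $O(B)$ of the origin. Let $\Theta$ be a set of $\gg(T/W)^n$ points of size $O(T)$ in one residue class of $\mathbf Z^n$ modulo $W$. Assume that for all $\theta\in\Theta$ and all $i$:

* **(a)** $\lambda_i^\theta$ has coefficients in $O_E$, and is surjective modulo every large prime;
* **(b)** $\lambda_i^\theta(\mathcal V)\subset\mathcal X_i\cap B\Omega_i$.

**Proposition 5.1.** *Under these assumptions,*
$$\mathbb E_{x\in\mathcal V}\,\nu(F(x))\Bigl(\mathbb E_{\theta\in\Theta}\prod_{i=1}^rf_i(\lambda_i^\theta x)-1\Bigr)^2\ll\delta+o(1).$$

*Proof.* Put $t=2r$. List the forms $\lambda_i^\theta,\lambda_i^{\theta'}$ as $\lambda_1,\dots,\lambda_t$, with corresponding functions $f_j$. We show that
$$I(\theta,\theta')=\mathbb E_{x\in\mathcal V}\,\nu(F(x))\prod_{j=1}^tf_j(\lambda_jx)$$
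has mean $1+O(\delta)+o(1)$ on $\Theta^2$. The same proof works when some of the $f_j$ are replaced by $1$. Expanding the square then gives the result.

**Step 1: exceptional primes.** If $\lambda_j$ has coefficients $(l,l')$, put $v_j^0=(l',-l)$. Over $\mathbf Q(\theta,\theta')$, the polynomial $F(x)$ is coprime to $\operatorname{Nm}\lambda_jx$. It is also coprime to $F(x+hv_j^0)$, where $h$ is a new $E$-valued variable.

Indeed, a common absolutely irreducible factor would be invariant under translation by $\ker\lambda_j$. As a factor of $F$, it is defined over $\overline{\mathbf Q}$. So it would be invariant under both $\ker\lambda_i^\theta$ and $\ker\lambda_i^{\theta'}$ for some $i$. These span the whole space, a contradiction.

Spreading out, we get a nonzero $\Delta\in\mathbf Z[\theta,\theta']$ such that these pairs remain coprime modulo every $p\nmid\Delta(\theta,\theta')$. We take $\Delta$ to be divisible by every $\operatorname{Nm}\det(\lambda_i,\lambda_j)$ with $i\ne j$.

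Suppose $\Delta(\theta,\theta')\ne0$. Put $Q=W|\Delta|$, let $\mathcal E$ be the set of large primes dividing $Q$, and put $\sigma=\sum_{p\in\mathcal E}1/p$. Let $v_j=c_jv_j^0$, where $c_j\in WO_E$ divides $Q$. For $E$-valued variables $h_j^0,h_j^1$, write $x_\omega=x+\sum_jh_j^{\omega_j}v_j$.

We claim that Lemma 3.1 applies to every subfamily of
$$F(x_\omega),\qquad\operatorname{Nm}\lambda_j(x_\omega)\qquad(\omega\in\{0,1\}^t,\ 1\le j\le t).\tag{5.1}$$
Here $\lambda_j(x_\omega)$ does not depend on $\omega_j$, and we list it only once. The individual densities are as required, by Lang–Weil and (a). Modulo a large $p\notin\mathcal E$, two members of the family either have independent uniform arguments, or are jointly distributed like one of the coprime pairs above. In both cases their common zeros have density $O(p^{-2})$.

**Step 2: atypical parameters.** The probability that $\Delta=0$ is $O(W/T)$. By (3.1) and (4.2), these pairs contribute $o(1)$. For the other pairs, Lemma 3.1 gives $I\ll_\delta e^{C\sigma}$ for a fixed $C>0$.

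Since $|\Delta|\le T^{O(1)}$, the primes above $\frac14\log T$ contribute $o(1)$ to $\sigma$. The product of all smaller primes is at most $T^{1/2}$. So in the full box and residue class containing $\Theta^2$, the pair $(\theta,\theta')$ equidistributes modulo the large primes in this range. Each such $p$ divides $\Delta$ with probability $O(1/p)$. Thus
$$\mathbb E_{\Theta^2}1_{\Delta\ne0}(e^{C\sigma}-1)\ll\prod_{p>w}(1+O(p^{-2}))-1+o(1)=o(1).$$
It therefore suffices to prove $I=1+O(\delta)+o(1)$ when $\Delta\ne0$ and $\sigma=o(1)$. Fix such a pair.

**Step 3: Cauchy–Schwarz.** Let all the $h$-variables range over $[H]\subset O_E$, where $H=\lfloor BT^{-C'}\rfloor$ and $C'$ is a large constant. Translation by $\sum h_jv_j$ moves a proportion $O(1/T)$ of $\mathcal V$ outside $\mathcal V$. By (3.1), it changes our averages by $o(1)$.

Put $\bar\nu_j=\bar\nu\circ\operatorname{Nm}\circ\lambda_j$. For $J\subset\{1,\dots,t\}$, define $x_\omega$ using only the directions in $J$, and put
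$$\mathcal W_J=\prod_{j\in J}\ \prod_{\omega\in\{0,1\}^{J\smallsetminus\{j\}}}\bar\nu_j(x_\omega).$$
Let $G_j$ be functions of $\lambda_jx$ with $|G_j|\le\bar\nu_j$, and let $|\Phi|\le T^{o(1)}$. Then
$$\Bigl|\mathbb E_x\Phi(x)\prod_{j\in J}G_j(x)\Bigr|^{2^{|J|}}\ll\mathbb E_{x,h^0,h^1}\mathcal W_J\prod_{\omega\in\{0,1\}^J}\Phi(x_\omega)+o(1).\tag{5.2}$$

To see this, translate $x$ by $\sum_{j\in J}h_jv_j$, and apply Cauchy–Schwarz once for each $j\in J$, duplicating $h_j$. At that step the copies of $G_j$ do not depend on $h_j$, and their majorants serve as the weight. The factor lost is the mean of a subproduct of $\mathcal W_J$, which is $1+o(1)$ by Step 1.

Take $J=\{1,\dots,t\}$ and $\Phi=\nu\circ F-1$. On expanding the product of the $\Phi(x_\omega)$, each term has mean $\pm1+o(1)$, and the signs cancel. Hence
$$I=\mathbb E_x\prod_jf_j(\lambda_jx)+o(1).$$

**Step 4: passing to dense models.** Tile the part of $\mathcal X_j$ near $B\Omega_j$ by cells with parameters $Q,H$. Proposition 4.1, with $s=t$, gives a function $g_j$ on their union. We replace each $f_j$ by $g_j$ in turn. By symmetry it suffices to treat $j=1$, with all the other factors bounded by $O_\delta(\bar\nu_j)$.

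Choose $c_1=W$, and $c_j=Q/\lambda_1(v_j^0)$ for $j\ge2$, so that $\lambda_1(v_j)=Q$. Apply (5.2) with $J=\{2,\dots,t\}$ and $\Phi=(f_1-g_1)\circ\lambda_1$.

We may remove the weight $\mathcal W_J$. Translating $x$ by $h_1v_1$ leaves $\Phi$ unchanged, so $\mathcal W_J$ can be replaced by its average $\overline{\mathcal W}$ over $h_1$. Put $\mathcal M=\prod_{\omega\in\{0,1\}^J}\bar\nu_1(x_\omega)$. By Step 1, $\mathbb E\,\mathcal M\overline{\mathcal W}^{\,l}=1+o(1)$ for $l=0,1,2$. So $\mathbb E\,\mathcal M|\overline{\mathcal W}-1|=o(1)$ by Cauchy–Schwarz.

What remains is
$$\mathbb E_x\,\mathbb E_{h^0,h^1}\prod_{\omega\in\{0,1\}^J}(f_1-g_1)\Bigl(\lambda_1x+Q\sum_{j\in J}h_j^{\omega_j}\Bigr).\tag{5.3}$$
The inner average is nonnegative. Translate $x$ once more by $hv_2$, with $h\in[H]$. For given $x$, only $O(1)$ cells are involved. Let $\Phi_x(y)$ be the restriction of $(f_1-g_1)(\lambda_1x+Qy)$ to those cells. By nonnegativity, the contribution of $x$ is at most
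$$H^{-d}\sum_{y\in O_E}\mathbb E_{h^0,h^1}\prod_\omega\Phi_x\bigl(y+\omega\cdot(h^1-h^0)\bigr).$$

The distribution of $h_j^1-h_j^0$ has a nonnegative Fourier transform of total mass $H^{-d}$. Expand it, absorb the characters into the factors $\Phi_x$, and apply the Gowers–Cauchy–Schwarz inequality. Multiplication by a character preserves the $U^t$ norm, which dominates the $U^{t-1}$ norm. So the last display is $O(\|\Phi_x\|_{U^t}^{2^{t-1}})=o(1)$. Thus (5.3) is $o(1)$, and
$$I=\mathbb E_x\prod_jg_j(\lambda_jx)+o(1).$$

**Step 5: the main term.** We have $1\ge\prod g_j\ge1-\sum(1-g_j)$. By (a), $\lambda_1x$ lies in an irregular cell with probability $O(\sigma)=o(1)$. Otherwise $\lambda_1x+Q[H]$ is covered by at most $2^d$ regular cells. Translating by $hv_2$ and using Proposition 4.1, we get
$$\mathbb E_x(1-g_1(\lambda_1x))\ll\delta+o(1).$$
The same holds for every $j$, which completes the proof. ∎

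## 6. Proof of Proposition 2.1 in case (Q)

Identify $k^2$ with $K$ by $(x,y)\mapsto x-a_0y$. Then $O_k^2$ becomes the order $O=O_k[a_0]$; let $c$ be its index in $O_K$. Define $\ell_i:K\to k$ by $\ell_i(x-a_0y)=x-a_iy$. Its kernel is spanned by $a_i-a_0$, which is a unit outside $S$.

The local solutions of §2 give a datum over $K$ for $i=0$, and data over $k$ for $i\ge1$. They satisfy $\ell_i(\xi_0)=\xi_i$ and $\ell_i(\xi_{0,\infty})=\xi_{i,\infty}$. Use the scale $B$ for $i\ge1$. For $i=0$, use the scale $A=B/T^{m_0}$, and a parameter $\delta_0$ in place of $\delta$.

For a small fixed $\varepsilon>0$, let $\mathcal V$ be the set of $\beta\in O$ with $\beta\equiv\xi_0\bmod W\widehat O$ that lie in the cube of side $\varepsilon A$ centred at $A\xi_{0,\infty}$. Put
$$\Theta=\{\theta\in1+cWO_{L_0}:\ |\theta/T-1|<\varepsilon,\ \operatorname{Nm}\theta\text{ squarefree}\},$$
$$\lambda_i^\theta(\beta)=\ell_i(N_{L_0/K}(\theta)\beta),\qquad F(\beta)=\operatorname{Nm}\beta .$$

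We check the hypotheses of §5, with $E=k$. Write $\alpha=N_{L_0/K}(\theta)$.

* Lemma 3.2 shows that $\Theta$ is large enough.
* The kernel of $\lambda_i^\theta$ is $k(a_i-a_0)/\alpha$. Since the norm map is dominant, the $2r$ kernels are distinct for generic $\theta,\theta'$.
* We have $\alpha\in1+WO$, and $\alpha/T^{m_0}$ is close to $1$. This gives integrality of the coefficients, and (b).
* Suppose that $\lambda_i^\theta$ vanishes modulo a prime $\mathfrak p$ of $k$ above a large $p$. Then the ideal generated by $\alpha$ in $O_K/\mathfrak pO_K$ lies in a line spanned by a unit, so it is zero. This gives $p^2\mid\operatorname{Nm}\theta$, which is excluded. So (a) holds.

Tile all but $o(|\mathcal V|)$ points of $\mathcal V$ by cells with $Q=cW$ and $H=\lfloor A/T\rfloor$. These are regular. Fix $\delta_0$ so small that Proposition 4.1 gives $\mathbb E_{\mathcal V}f_0\ge1/2$. By (4.2),
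$$\mathbb E_{\beta\in\mathcal V}\,\nu(F(\beta))1_{f_0(\beta)>0}\gg1.$$
Now take $\delta$ small compared with this lower bound. By Proposition 5.1 there are $\beta$ and $\theta$ with $f_0(\beta)>0$ and $f_i(\ell_i(\alpha\beta))>0$ for all $i\ge1$.

Write $\beta=b_0N_{L_0/K}(u')$ and $\ell_i(\alpha\beta)=b_iN_{L_i/k}(u_i)$ accordingly. Put $u_0=\theta u'$ and $x-a_0y=\alpha\beta$. This solves (1.2). If $\varepsilon$ and the neighbourhoods in the data are small, it has the required approximation properties.

Finally, $|\operatorname{Nm}\theta|=B^{o(1)}$, while the prime factors of $\operatorname{Nm}u'$ outside $S$ exceed $B^{\delta_0}$. So $\operatorname{Nm}u_0$ is squarefree outside $S$. ∎

## 7. Proof of Proposition 2.1 in case (C)

Drop the index $0$, and now put $d=[k:\mathbf Q]$. Let $\tau:K\to k$ be the coefficient of $a^2$ in the basis $1,a,a^2$. We must solve $\tau(bN_{L/K}(u))=0$.

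Define a cross product on $K$ by
$$\tau((e\times e')z)=\det(e,e',z)\quad\text{for all }z\in K,$$
and put $F(e,e')=\operatorname{Nm}(e\times e')$. Up to nonzero constants, the geometric coordinates of $e\times e'$ are the forms
$$e_je'_l-e_le_j',\tag{7.1}$$
where $j,l$ are distinct embeddings of $K$ that agree on $k$. These $3d$ forms are irreducible, pairwise non-proportional, and permuted transitively by Galois. So $F$ is irreducible over $\mathbf Q$.

We use two data over $K$.

* The first is given by $(L,b,\hat u,u_\infty)$ at scale $B$. It yields $f,\mathcal X,\Omega$, and we have $\tau(\xi)=0$ and $\tau(\xi_\infty)=0$.
* The second is given by $(L,1,1,1)$ at scale $A=B_1^2$, where $B_1=B/T$, with a small fixed parameter $\delta_0$. It yields $f_0$ and $\Omega_0$. Shrink $\Omega_0$ so that $\xi_\infty/\Omega_0$ lies in the interior of $\Omega$.

Let $\mathcal B$ be the set of $\beta\in(1+WO_K)\cap A\Omega_0$ with $f_0(\beta)>0$. Tiling by cells, Proposition 4.1 and (4.2) give
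$$\sum_{\beta\in\mathcal B}\nu(\operatorname{Nm}\beta)\gg(A/W)^{3d}.\tag{7.2}$$

**Step 1: writing $\beta$ as a cross product.** For $\beta\in\mathcal B$, the lattice $\{\alpha\in O_K:\tau(\alpha\beta)=0\}$ has rank $2d$ and covolume $O(A^d)$. Let $e$ be a shortest nonzero vector, and $e'$ a shortest vector outside $ke$. The first $d$ successive minima are at least $|e|$, and the others are at least $|e'|$. Minkowski's second theorem gives $|e||e'|\ll A$.

We have $e\times e'=c\beta$ for some $c\in k^*$. All conjugates of $\beta$ have size $\asymp A$, so $|c|\ll1$. No prime of $k$ divides $\beta$, since $\operatorname{Nm}\beta$ is squarefree. So $c$ has bounded denominator, and therefore lies in a fixed finite set. Shrinking $\mathcal B$ while keeping (7.2), we may assume that $c$ is the same for all $\beta$. Note that $\nu(F(e,e'))=\nu(\operatorname{Nm}\beta)$.

The pairs in $O_K^2$ with cross product in $c(1+WO_K)$ occupy only $O(W^{3d})$ of the $W^{6d}$ classes modulo $W$. Call these classes *admissible*. To verify the bound, work one prime at a time.

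* Outside a fixed finite set of primes, $\mathrm{SL}_3(O_k/\mathfrak p^j)$ acts transitively on the primitive vectors. So a given primitive vector is the cross product of a proportion $(1-q^{-2})q^{-3j}$ of all pairs, where $q=|O_k/\mathfrak p|$.
* At each remaining prime, the cross product is a submersion along the compact fibre over $c$. So the proportion is $O(q^{-3j})$.

**Step 2: many pairs are balanced.** Consider the $\beta$ with $U/2<|e|\le U$, where $U\ll B_1$. Each gives $\gg(A/U^2)^d$ pairs $(e,e'+he)$ with $h\in O_k$. These pairs have cross product $c\beta$ and lie in a box with sides $O(U)$ and $O(A/U)$.

Suppose $U\ge B^{1/2}$. Apply Lemma 3.1 to $F$ in each admissible class. The total $\nu(F)$-mass of the admissible pairs in this box is $O((A/W)^{3d})$. So these $\beta$ contribute
$$O\bigl((U^2/A)^d(A/W)^{3d}\bigr)$$
to (7.2). For $U<B^{1/2}$, use (3.1) instead of Lemma 3.1; the total contribution is then $O(A^{3d}B^{-1/2})$.

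Sum over dyadic $U$. We find that (7.2) still holds when restricted to the $\beta$ with $|e|,|e'|\asymp B_1$.

Let $D$ be a fixed, sufficiently divisible integer, and let $\varepsilon>0$ be small and fixed. Split these pairs among the $O(W^{3d})$ possible classes modulo $DW$, and among $O(1)$ cubes of side $\varepsilon B_1$. Choose the class and cube carrying the most mass.

Let $\mathcal V$ be the set of all $(e,e')/D$ with $(e,e')$ in this class and cube. Let $\mathcal V_0\subset\mathcal V$ be the subset coming from $\mathcal B$. Since $|\mathcal V|\asymp A^{3d}/W^{6d}$,
$$\mathbb E_{x\in\mathcal V}\,\nu(F(x))1_{\mathcal V_0}(x)\gg1.\tag{7.3}$$

**Step 3: the linear forms.** For $\theta\in O_k^2$ and $x\in K^2$, put $\lambda^\theta x=\theta_1x_1+\theta_2x_2$. Choose $x_*=(e_*,e_*')/D\in\mathcal V_0$, coming from $\beta_*\in\mathcal B$.

Over any completion, an element $\alpha$ with $\tau(\alpha\beta_*)=0$ equals $\lambda^\theta x_*$ for the $\theta$ determined by
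$$\theta_1c\beta_*=D\,\alpha\times e_*',\qquad\theta_2c\beta_*=D\,e_*\times\alpha.$$
At the primes dividing $W$, apply this to $\alpha=\xi/\beta_*$, which is congruent to $\xi$ modulo $W$. As $D$ is sufficiently divisible in terms of $K$, $a$ and $c$, the solution $\hat\theta$ is integral. At infinity, apply it to $\alpha=B_1\xi_\infty A/\beta_*$. The solution $\theta_\infty$ is bounded independently of $\varepsilon$.

Let $\Theta$ be the set of $\theta\in O_k^2$ such that

* $\theta\equiv\hat\theta\bmod DW$ and $|\theta/T-\theta_\infty|<\varepsilon$;
* $\theta_1\ne0$, and $\theta_1,\theta_2$ have no common prime factor above a large prime.

The packing argument of Lemma 3.2 shows that the second condition removes a proportion $o(1)$. So $|\Theta|\gg(T/W)^{2d}$, and (a) holds. For $x\in\mathcal V$ and $\theta\in\Theta$ we have
$$\lambda^\theta x\in\mathcal X,\qquad\lambda^\theta x/B=\xi_\infty A/\beta_*+O(\varepsilon).$$
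This gives (b), provided $\varepsilon$ was chosen small.

Apply Proposition 5.1 with $E=K$, $r=1$, and $\delta$ small compared with the bound (7.3). By Cauchy–Schwarz,
$$\mathbb E_{x\in\mathcal V}\mathbb E_{\theta\in\Theta}\,1_{\mathcal V_0}(x)\nu(F(x))f(\lambda^\theta x)\gg1.$$
By (3.1), some $\theta$ therefore has at least $B^{6d-o(1)}$ points $x=(e,e')/D\in\mathcal V_0$ with $f(\alpha)>0$, where $\alpha=\lambda^\theta x$.

**Step 4: coprimality.** Fix this $\theta$. The map $x\mapsto(\alpha,e')$ is injective, and $\alpha\times e'=\theta_1c\beta/D$. Suppose that a prime $p$ divides both $\operatorname{Nm}\alpha$ and $\operatorname{Nm}\beta$. Then $p$ is large, so $p>B^\delta$, and $p\mid F(\alpha,e')$.

There are $O(B^{3d})$ choices of $\alpha$, and $O_\delta(1)$ choices of $p$ for each. Since $p^2\nmid\operatorname{Nm}\alpha$, at most one geometric coordinate of $\alpha$ vanishes modulo $p$. By (7.1), $F(\alpha,\cdot)$ is then a nonzero polynomial modulo $p$. This leaves $O(B^{3d-\delta})$ choices of $e'$.

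So only $O_\delta(B^{6d-\delta})$ points are excluded. We may therefore choose $x$ with $\operatorname{Nm}\alpha$ and $\operatorname{Nm}\beta$ coprime.

Write $\alpha=bN_{L/K}(u')$ and $\beta=N_{L/K}(u'')$, as provided by $f$ and $f_0$. Put $u=u'u''$. Since $\alpha$ lies in the $k$-span of $e$ and $e'$,
$$\tau(bN_{L/K}(u))=\tau(\alpha\beta)=0.$$
The norm of $u$ is squarefree outside $S$. Also $u$ is close to $\hat u$ above $S$, and $(AB)^{-1/m}u$ is close to $u_\infty$.

The scale $AB=B^3/T^2$ takes every sufficiently large real value. This proves Proposition 2.1, and with it Theorem C, Theorem A and Corollary B. ∎
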